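\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}\newcommand{\cH}{\mathcal H}
\newcommand{\fc}{\mathfrak c}\newcommand{\fg}{\mathfrak g}\newcommand{\fa}{\mathfrak a}

\title{Character varieties of punctured spheres, toroidal Lie algebras, and monodromic Weyl group actions}
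\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We identify the homology of every generic $\GL_n$-character variety of a punctured sphere with a root space of a toroidal Lie algebra, taken in its vertex operator realization. This expresses the mixed Hodge numbers as root multiplicities, gives all the relations in the cohomology ring, and determines the monodromic Weyl group action.
\end{abstract}

\tableofcontents

\section{Introduction}

Modified Kostka polynomials enter geometry through the kernel $\mathbb H_n(z,w)$ of Hausel, Letellier and Rodriguez-Villegas \cite{HLV}, which is expected to list the mixed Hodge numbers of generic character varieties. Ballandras \cite{Ba1} used this kernel to read some structure coefficients of the algebra spanned by Kostka polynomials as traces of Weyl group elements. On the additive side, that of quiver varieties, Lie theory stands behind such formulas. A Kac--Moody algebra acts on the cohomology \cite{Na}, and the middle Betti numbers are root multiplicities, as Kac conjectured \cite{CBV,Ha}. In this article we find the corresponding structure on the multiplicative side, in genus zero. The Kac--Moody algebra is replaced by its double loop algebra, and the root spaces then account for the whole cohomology with its weight filtration.

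The varieties are defined as follows. Let $\mathcal C_1,\dots,\mathcal C_k$ be semisimple conjugacy classes in $\GL_n(\C)$, where $\mathcal C_j$ has distinct eigenvalues $\xi_{j,b}$ with multiplicities $\mu_{j,b}$. We assume them \emph{generic}. This means that the product of all the eigenvalues is $1$, and that for $0<r<n$ no choice of $r$ eigenvalues from each class has product $1$. Put
\[
\mathfrak M:=\big[\{(X_1,\dots,X_k)\in\mathcal C_1\times\dots\times\mathcal C_k\mid X_1\cdots X_k=1\}/\GL_n\big].
\]
The coarse space $\cM$ is a smooth affine variety \cite{HLV}. Cohomology has rational coefficients throughout, so $H^*(\mathfrak M)=H^*(\cM)\otimes H^*(B\Gm)$.

The multiplicities $\mu$ define a vector $v$ in the root lattice of a star-shaped diagram. Write $\xi_{j,b}=e^{-2\pi i\lambda_{j,b}}$ and $d:=n-\sum\mu_{j,b}\lambda_{j,b}$. Adjoin a null vector $\delta$ to the lattice and put $\gamma:=v+d\delta$. By genericity $\gamma$ is primitive. In the vertex algebra of the enlarged lattice, the vectors $e^{\alpha_i+m\delta}$ generate a Lie conformal algebra $\fc$, with translation operator $D$. Its modes form the positive half of the toroidal algebra of the diagram, in the vertex realization of Moody--Rao--Yokonuma \cite{MRY}. The root spaces lying over $\gamma$ are copies of $\fg_\gamma:=\fc_\gamma/D\fc_\gamma$, a space with a natural bigrading (Section \ref{s2}).

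\begin{theorem}\label{A}
Pairing with tautological classes gives isomorphisms
\[
H_*(\mathfrak M)\cong\fc_\gamma,\qquad H_*(\cM)\cong\fg_\gamma .
\]
The mixed Hodge structure of $\cM$ is of Tate type, and
\[
\dim \mathrm{gr}^W_{2(l+m)}H^{2l}(\cM)=\dim\fg_\gamma^{\,l,m}.
\]
\end{theorem}

This theorem has an elementary form. Let $W_{j,b}$ be the eigenbundles on $\mathfrak M$. Let $\bar E$ be the Deligne extension of the universal local system with residues $\lambda_{j,b}$, and let $V_0$ be its fibre at a point. The tautological classes are
\[
p_{j,b,l}:=l!\,\ch_l(W_{j,b}),\qquad
\phi_l:=l!\,\ch_l\big(R\Gamma(\mathbb P^1,\bar E)-\tfrac dn V_0\big),\qquad l\ge1 .
\]
A \emph{word} of type $\mu$ is an $n\times k$ array $\mathbf w$ whose $j$-th column contains the letter $b$ exactly $\mu_{j,b}$ times. Let $h_{aa'}$ be the number of columns in which the rows $a$ and $a'$ differ. For a polynomial $c$ in the tautological classes, define $c_{\mathbf w}(x,y)$ by the substitution
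\[
p_{j,b,l}=\sum_{a:\ \mathbf w_{aj}=b}x_a^l,\qquad \phi_l=\sum_{a=1}^n y_ax_a^l,\qquad\text{where } y_1+\dots+y_n=0 .
\]

\begin{theorem}\label{B}
The tautological classes generate $H^*(\mathfrak M)$. A polynomial $c$ in them vanishes if and only if, for every word $\mathbf w$ of type $\mu$, the expansion of
\[
c_{\mathbf w}(x,y)\prod_{a<a'}(x_a-x_{a'})^{2-h_{aa'}}
\]
in the domain $|x_1|>\dots>|x_n|$ has no term in which $x_1,\dots,x_{n-1}$ all have negative exponents.
\end{theorem}

A monodromic Weyl group action on character varieties was constructed by Mellit \cite{Me2} for one regular puncture, and Ballandras \cite{Ba1,Ba2} points out the lack of a general construction. In genus zero the answer differs from the additive case, because the group is affine. Let $W_\mu$ be the group permuting eigenvalues of equal multiplicity at each puncture. Let $\mu^\perp$ be the lattice of integer arrays $\eta$ with $\sum\eta_{j,b}\mu_{j,b}=0$.

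\begin{theorem}\label{C}
\begin{enumerate}
\item As the generic eigenvalues vary, the spaces $H^*(\cM)$ form a $W_\mu$-equivariant local system. Its monodromy factors through $W_\mu\ltimes\mu^\perp$. The group $W_\mu$ permutes the classes $p_{j,b,l}$ and fixes the $\phi_l$. An element $\eta\in\mu^\perp$ fixes the $p_{j,b,l}$ and sends $\phi_l$ to $\phi_l+\sum\eta_{j,b}\,p_{j,b,l}$.
\item Fix a vertex $\infty$ of the diagram. The non-negative modes of the fields $e^{\pm\alpha_i+m\delta}$, $i\ne\infty$, act locally nilpotently on $\bigoplus_{v_\infty=1}\fc_\gamma$, whose summands of positive rank are the spaces $H_*(\mathfrak M)$. This module is generated by the vectors $D^le^{\alpha_\infty+m\delta}$.
\end{enumerate}
\end{theorem}

Here is the closest earlier work. Loop Kac--Moody algebras were attached to parabolic sheaves on $\mathbb P^1$ by Schiffmann \cite{Sc} and Crawley-Boevey \cite{CB}, and to the components of the parabolic nilpotent cone by Pouchin \cite{Po}. Hall algebras of Higgs sheaves, and of sheaves on $(-2)$-curves, are studied in \cite{SS,DPSSV}. Yamakawa \cite{Ya} obtained an action of the ordinary Kac--Moody algebra from multiplicative quiver varieties. Tautological generation is known by Markman's method \cite{Ma,Me3}. The relations were found by Hausel--Thaddeus \cite{HT} for rank two Higgs bundles and by Earl--Kirwan \cite{EK} for vector bundles; see \cite{Me3} for the state of the problem. Schiffmann--Vasserot \cite{SV} recently computed the pure part of the cohomology for closed surfaces.

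The proof works with sheaves on a symplectic surface, as in \cite{DDP,LL}. We move the stability condition along a ray until a given cycle has become unstable, and we show that each wall contributes brackets of smaller classes. The flops at the walls go back to Thaddeus \cite{Th}. The idea of writing wall-crossing in a vertex algebra is due to Joyce \cite{Jo}.

Three things are not proved here. We do not treat positive genus. We do not show that the Serre relations are a complete set of relations for $\fc$. We do not prove the formula conjectured in \cite{HLV}; Section \ref{s6} turns its genus zero case into a character formula for $\fc$.

\section{Vertex operators}\label{s2}

\subsection{Generalities}

\begin{notations}[Star-shaped diagram]
Fix $N\ge2$. The set of vertices $I$ consists of a central vertex $0$ and of $k$ legs $[j,1],\dots,[j,N-1]$. The root lattice $L$ has basis $(\alpha_i)_{i\in I}$ and carries the Cartan form. We put $\hat L:=L\oplus\Z\delta$, with $\delta$ in the radical.

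The \emph{rank} of $\gamma=v+d\delta$ is $n:=v_0$. Its \emph{type} is the array $\mu_{j,b}:=v_{[j,b-1]}-v_{[j,b]}$, $1\le b\le N$, where $v_{[j,0]}=n$ and $v_{[j,N]}=0$. Then
\begin{equation}\label{norm}
(v,v)=(2-k)n^2+\sum_{j,b}\mu_{j,b}^2 .
\end{equation}
A \emph{line root} is a vector of rank one with $\mu\ge0$. A \emph{leg root} is a vector $\alpha_{[j,b]}+\dots+\alpha_{[j,b']}+m\delta$. Subtracting it moves one unit of $\mu_j$ from position $b'+1$ to position $b$. A vector of positive rank is \emph{regular} if all the $\mu_{1,b}$ are $0$ or $1$. A regular vector has a coordinate equal to $1$, at the centre or on the first leg.
\end{notations}

Let $R:=\Q[p_{i,l}\mid i\in I\cup\{\delta\},\ l\ge1]$. Given virtual bundles $V=(V_i)_{i\in I\cup\{\delta\}}$ and $c\in R$, we define $c(V)$ by setting $p_{i,l}=l!\ch_l(V_i)$. The notation $Ve^z$ means that $z$ is added to all the Chern roots.

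Let $\V=\bigoplus_\gamma\V_\gamma$ be the vertex algebra of the even lattice $\hat L$ \cite{Ka}, with $Y(a,z)=\sum_l a_{(l)}z^{-l-1}$. We identify $\V_\gamma$ with the graded dual of $R$: the vector $e^\gamma$ is evaluation at $0$, and for $h\in\hat L$ the creation operator $h(-l)$ is adjoint to $l\sum_i h_i\,\partial/\partial p_{i,l}$. When pairing with $\V_\gamma$, the ranks of the $V_i$ are the coordinates of $\gamma$. Then $e^{zD}$ is adjoint to $V\mapsto Ve^z$. The usual product formula for vertex operators reads
\begin{equation}\label{prod}
\langle Y(e^{\beta_1},x_1)\cdots Y(e^{\beta_r},x_r)1,\,c\rangle
=\pm\prod_{a<a'}(x_a-x_{a'})^{(\beta_a,\beta_{a'})}\;c\big|_{p_{i,l}=\sum_a\beta_{a,i}x_a^l},
\end{equation}
expanded in $|x_1|>\dots>|x_r|$.

For $a\in\V_{\gamma'}$ and $b\in\V_{\gamma''}$ we have, as in Joyce's construction \cite{Jo,BLM},
\begin{equation}\label{Y}
\langle Y(a,z)b,c\rangle=\pm\Big\langle a\otimes b,\ c(V'e^z+V'')\prod_{\theta\in\Theta}(z-\theta)\Big\rangle .
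\end{equation}
The product is over the Chern roots of $\Theta:=\sum_{i,i'\in I}(\alpha_i,\alpha_{i'})\,V_i'^{\vee}\otimes V''_{i'}$, and it is expanded in $z^{-1}$. To check \eqref{Y}, take for $a$ and $b$ the coefficients of two products as in \eqref{prod}. Such coefficients span $\V$, and the formula is then \eqref{prod} with $z$ added to the variables of $a$.

Isometries of $\hat L$ lift to automorphisms of $\V$. We shall use the permutations $\mathfrak S_N^k$ of the positions, and the \emph{translations} $\gamma\mapsto\gamma+\eta(v)\delta$ for $\eta\in\Hom(L,\Z)$.

\subsection{The toroidal algebra}

\begin{definition}
Let $\fc\subset\V$ be the smallest subspace that contains the vectors $e^{\alpha_i+m\delta}$, for $i\in I$ and $m\in\Z$, and is stable under $D$ and under the products $a_{(l)}b$, $l\ge0$.
\end{definition}

By \eqref{prod}, for $l\ge0$,
\begin{equation}\label{simple}
e^\beta_{(l)}e^{\beta'}=0\ \text{ if }l\ge-(\beta,\beta'),\qquad
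e^\beta_{(0)}e^{\beta'}=\pm e^{\beta+\beta'}\ \text{ if }(\beta,\beta')=-1 .
\end{equation}
The Lie algebra of modes $\fc[x^{\pm1}]/(D+\partial_x)$ is generated by the elements $e^{\alpha_i+m\delta}\otimes x^l$. By \eqref{simple} they satisfy the Serre relations, and a bracket of two of them depends on the loop indices only through $m+m'$ and $l+l'$. These are the relations of the positive half of the toroidal algebra. When $\fc_\gamma$ is free over $\Q[D]$, as it is in Theorem \ref{A}, each root space over $\gamma$ is a copy of $\fg_\gamma$.

\begin{lemma}\label{span}
\begin{enumerate}
\item If $\gamma$ has rank $n>0$, then $\fc_\gamma$ is spanned by the vectors
\[
e^{\beta_1}_{(l_1)}\cdots e^{\beta_{n-1}}_{(l_{n-1})}D^{l_n}e^{\beta_n},
\]
where the $\beta_a$ are line roots with sum $\gamma$ and $l_a\ge0$.
\item The part of $\fc$ of positive rank is stable under $e^{\pm\beta}_{(l)}$ for every leg root $\beta$ and $l\ge0$.
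\item If $v_\infty=1$, then $\fc_\gamma$ is spanned by the images of the vectors $D^le^{\alpha_\infty+m\delta}$ under products of operators $e^{\alpha_i+m'\delta}_{(l')}$ with $i\neq\infty$ and $l'\ge 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{simple}, $e^\beta\in\fc$ for every leg root and every line root $\beta$. The pairing of a leg root with a line root is $0$ or $\pm1$. Hence the operators in (2) preserve the $\Q[D]$-span of the $e^\beta$ with $\beta$ a line root. By the Jacobi identity they preserve the subalgebra that this span generates, which is therefore the part of $\fc$ of positive rank. The Jacobi identity and skew-symmetry rewrite any iterated product as a combination of nested ones, with a prescribed factor in the last position. This gives (1) and (3).
\end{proof}

The zero modes of the vectors $e^{\pm\alpha_{[j,b]}}$ define an action of $\mathfrak{sl}_N^k$ on $\V$. It preserves $n$ and $d$, and $\V_\gamma$ has weight $\mu$. A submodule of rank $n$ whose weights are all non-negative is a sum of tensor products of Schur modules of degree $n$.

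For $n>0$ we put
\[
\phi_l:=p_{\delta,l}-\tfrac dn\,p_{0,l},\qquad p_{j,b,l}:=p_{[j,b-1],l}-p_{[j,b],l},
\]
with the same conventions as for $\mu$. We give $p_{j,b,l}$ the bidegree $(l,0)$ and $\phi_l$ the bidegree $(l,1)$.

\begin{lemma}\label{ideal}
For $n>0$, the annihilator $J\subset R$ of $\fc_\gamma$ is the set of polynomials satisfying the condition of Theorem \ref{B}. It is bihomogeneous and does not depend on $d$. It is invariant under the substitutions of Theorem \ref{C}(1), even for rational $\eta$.
\end{lemma}

\begin{proof}
A sequence of line roots with sum $\gamma$ is the same thing as a word of type $\mu$ together with integers $d_1+\dots+d_n=d$. By \eqref{norm}, $(\beta_a,\beta_{a'})=2-h_{aa'}$. By \eqref{prod}, pairing $c$ with the vector of Lemma \ref{span}(1) extracts the coefficient of $x_1^{-l_1-1}\cdots x_{n-1}^{-l_{n-1}-1}x_n^{l_n}$, up to a non-zero factor, at $y_a=d_a-d/n$. These points $y$ are Zariski dense in the hyperplane $\sum y_a=0$. This proves the first claim.

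The condition is homogeneous in $x$ and in $y$. The group $W_\mu$ permutes the words. The substitution attached to $\eta$ translates $y$ inside the hyperplane.
\end{proof}

Thus $\fc_\gamma$ is bigraded. Since $D$ has bidegree $(1,0)$, so is $\fg_\gamma=\bigoplus\fg_\gamma^{\,l,m}$.

\section{Construction in terms of sheaves on a rational surface}

\subsection{The surfaces}

Let $o_1,\dots,o_k\in\mathbb P^1$ be the punctures, and put $K_{\log}:=K_{\mathbb P^1}(o_1+\dots+o_k)$. The residue identifies the fibre of $K_{\log}$ at $o_j$ with $\C$. Let $t=(t_{j,b})\in\fa:=\C^{kN}$. In the projective completion of $K_{\log}$, blow up successively the points $t_{j,1},\dots,t_{j,N}$ of the strict transform of the fibre over $o_j$, for each $j$. This gives a surface $\bar S_t$.

The \emph{boundary} of $\bar S_t$ is the union of the section at infinity and of the strict transforms of the $k$ fibres. Its complement $S_t$ has trivial canonical bundle. Scaling the fibres of $K_{\log}$ gives an action of $\Gm$ on the family, which covers the scaling of $\fa$.

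Let $Z$ and $E_{j,b}$ be the total transforms of the zero section and of the exceptional curves. The divisor classes orthogonal to all boundary components are the classes
\[
[v]:=nZ-\sum\mu_{j,b}E_{j,b},\qquad v\in L,
\]
and $[v]\cdot[v']=-(v,v')$. On $S_0$ the class $[\alpha_i]$ is represented by a $(-2)$-curve $C_i$. Let $\Lambda_0$ be the line bundle of a fibre, and put $\Lambda_{[j,b]}:=\mathcal O(E_{j,b+1}+\dots+E_{j,N})$. Then $\Lambda_i\cdot[v]=v_i$.

A compact curve of class $[v]$ in $S_t$ is determined by its image in $K_{\log}$, which has an equation $y^n+a_1y^{n-1}+\dots+a_n=0$ with $a_r\in H^0(K_{\log}^r)$. The pairs formed by $t$ and such a curve make up a closed subscheme $\mathcal B_v$ of an affine space on which $\Gm$ has positive weights. The origin is the curve $\sum v_iC_i\subset S_0$. In particular $v\ge0$ if $\mathcal B_v\ne\emptyset$.

Over $o_j$ the equation restricts to $\prod_b(y-t_{j,b})^{\mu_{j,b}}$. By the residue theorem for $a_1$, the linear form $\ell_v(t):=\sum\mu_{j,b}t_{j,b}$ vanishes on the scheme $\mathcal B_v$. Put $\fa_v:=\ker\ell_v$.

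\subsection{Moduli spaces}

We consider pure one-dimensional sheaves $F$ on $\bar S_t$ whose support avoids the boundary. Such a sheaf has \emph{class} $v+d\delta$ if $c_1(F)=[v]$ and $\chi(F)=d$. Fix a relatively ample class $H$. For $\sigma\in\Hom(L,\mathbb R)$, the $\sigma$-slope of $\gamma$ is
\[
\frac{d+\sigma(v)}{H\cdot[v]} .
\]
For a fixed class, the corresponding notion of stability depends only on the face containing $\sigma$ in a locally finite arrangement of rational hyperplanes. It is a twisted stability, so semistable sheaves on the family $\bar S_t$ have a moduli space which is projective over $\fa$ \cite{Si2,Yo}.

Let $\cN=\cN^\sigma_\gamma$ be the open part where the support avoids the boundary. It is proper over $\mathcal B_v$. Its fibre over the origin is the \emph{core} $\cL=\cL^\sigma_\gamma$. We call $\sigma$ \emph{generic} if no class $\gamma'$ with $0<v'<v$ has the slope of $\gamma$. Generic parameters exist when $\gamma$ is primitive.

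\begin{proposition}\label{moduli}
\begin{enumerate}
\item The stable locus of $\cN$ is smooth over $\fa_v$, with fibres of dimension $2-(v,v)$.
\item The class of a stable sheaf is either a leg root, or a vector of positive rank with $\mu\ge0$.
\item If $\gamma$ is primitive and $t\in\fa_v$ is general, then the fibre $\cN_t$ does not depend on $\sigma$ and consists of stable sheaves.
\item Let $\gamma$ be primitive and $\sigma$ generic. Then there is a universal sheaf. The restrictions from $H^*(\cN)$ to $H^*(\cL)$ and to every $H^*(\cN_t)$ are isomorphisms, and these groups are pure.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For $F$ stable, Serre duality gives $\Ext^2(F,F)=\C$ and $\dim\Ext^1(F,F)=2-(v,v)$. So $\cN$ is formally defined by one equation in $\Ext^1(F,F)\times\fa$. This equation divides $\ell_v$, which has non-zero differential. Hence it generates the same ideal as $\ell_v$.

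(2) In rank zero, the conditions $v\ge0$ and $(v,v)\le2$ force $v$ to be a positive root of one leg. In positive rank, use (1) to deform the sheaf to a general $t\in\fa_v$. There the $t_{j,b}$ are distinct for each $j$, so $E_{j,b}$ is an irreducible curve meeting the boundary. It is not a component of the support, and so $\mu_{j,b}=E_{j,b}\cdot[v]\ge0$.

(3) A subsheaf of class $\gamma'$ satisfies $\ell_{v'}(t)=0$. For general $t$ this forces $v'$ to be proportional to $v$. The comparison of slopes is then independent of $\sigma$. Equality is impossible for a proper subsheaf, because $\gamma$ is primitive.

(4) The integers $\chi(F)$ and $\chi(F\otimes\Lambda_i)$ are coprime, which gives the universal sheaf. The smooth variety $\cN$ is proper over a cone, so it has the cohomology of the projective variety $\cL$. This gives purity. For the fibres, restrict to a line in $\fa_v$ and apply Nakajima's theorem \cite[Appendix]{CBV}, \cite[Appendix B]{HLV}. It says that in a smooth $\Gm$-equivariant family over $\C$ in which all limits at $0$ exist and the fixed locus is complete, every fibre has the cohomology of the total space.
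\end{proof}

\subsection{Tautological classes}

For a family $F$ we put
\[
V_\delta:=R\Gamma(F),\qquad V_i:=R\Gamma(F\otimes\Lambda_i)-R\Gamma(F).
\]
Since $F$ vanishes near the boundary, the K\"unneth formula and Riemann--Roch give
\[
\ch F=\sum_{i\in I}\ch(V_i)\,[\alpha_i]+\ch(V_\delta)\,[\mathrm{pt}].
\]
Consequently, for two families,
\begin{equation}\label{rhom}
\ch\RHom(F',F'')=\ch\Theta .
\end{equation}

\begin{definition}
Let $\gamma$ be primitive and $\sigma$ generic. A class $u\in H_*(\cL)$ defines the functional $[u]:c\mapsto\int_uc(V)$. We let $\cH_\gamma\subset\V_\gamma$ be the $\Q[D]$-span of these functionals. Equivalently, $\cH_\gamma$ is the image of $H_*(\cL\times B\Gm)$.
\end{definition}

The space $\cH_\gamma$ does not depend on the choice of universal sheaf. By Proposition \ref{moduli} it can be computed on a general fibre $\cN_t$, so it does not depend on $\sigma$ either.

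Tensoring with the $\Lambda_i$ shows that translations permute the spaces $\cH_\gamma$. In positive rank $\mathfrak S_N^k$ permutes them as well, because the order in which distinct points are blown up does not matter. If $\beta$ is a leg root or a line root, the core is at most finite, so $\cH_\beta\subset\Q[D]e^\beta$.

\begin{lemma}[Markman]\label{markman}
The map $H_*(\cL\times B\Gm)\to\cH_\gamma$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $X$ be the fibre of $\cN$ over $t=0$, and let $e$ be its dimension, which is even. If $e=0$, then $X$ has at most one point, because $\chi(F,G)=2$ for $F,G\in X$. Assume $e>0$.

The variety $X$ is open in the moduli space of semistable sheaves on $\bar S_0$. That space is projective and fine for a general extension of $\sigma$ to the Picard group. Let $\bar X$ be a resolution of the closure of $X$ which is an isomorphism over $X$. For $F\in X$ and $G\in\bar X$ we have $F\otimes K\cong F$. Hence $\Hom(F,G)$ and $\Ext^2(F,G)$ vanish away from the diagonal.

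By \cite[Lemma 4]{Ma}, the class of the diagonal in $X\times\bar X$ is $c_e(-\RHom(F,G))$. This remains true after twisting $F$ by a line bundle, hence on $X\times B\Gm\times\bar X$. Therefore the image of $R$ in $H^*(X\times B\Gm)$ contains the image of $H^*(\bar X)$. By purity the latter is all of $H^*(X)$. The image of $R$ then also contains the generator of $H^*(B\Gm)$, since some $V_i$ has non-zero rank.
\end{proof}

On $\mathfrak M$ we put $V_{[j,b]}:=\bigoplus_{b'>b}W_{j,b'}$ and $V_\delta:=R\Gamma(\mathbb P^1,\bar E)$, and $V_0$ is as in the introduction.

\begin{proposition}\label{betti}
These classes induce an isomorphism $H_*(\mathfrak M)\cong\cH_\gamma$.
\end{proposition}

\begin{proof}
Replacing $\lambda_{j,b}$ by $\lambda_{j,b}-1$ adds $W_{j,b}$ to $V_\delta$, which is a translation. So we may assume $0\le\mathrm{Re}\,\lambda_{j,b}<1$.

Give the eigenspaces small general real weights of total degree zero. All our local systems are irreducible, hence stable for these weights. Tame non-abelian Hodge theory \cite{Si1,BB} identifies $\cM$ with a moduli space of stable parabolic Higgs bundles. Their residues are semisimple, with eigenvalues $t_{j,b}$ of multiplicities $\mu_{j,b}$. The real parts of the $t_{j,b}$ are proportional to the chosen weights, so $t$ is general in $\fa_v$. The identification keeps the underlying smooth bundle and its eigenspaces at the punctures.

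The spectral correspondence \cite{DDP,LL} identifies this moduli space with $\cN_t$. As in Proposition \ref{moduli}(3), stability is ordinary slope stability on both sides. The Higgs bundle is the direct image of $F$, and its eigenspaces are the restrictions of $F$ to the curves $E_{j,b}$. So the two definitions of the $V_i$ agree. We conclude by Proposition \ref{moduli}(4) and Lemma \ref{markman}.
\end{proof}

\section{Hecke correspondences and variation of stability}

The aim of this section is the following statement.

\begin{theorem}\label{main}
If $\gamma$ is primitive of rank $0<n\le N$, then $\cH_\gamma=\fc_\gamma$.
\end{theorem}

The bound on $n$ is harmless for character varieties. Lengthening the legs changes neither $\mathfrak M$ nor $\fc_\gamma$.

\subsection{Hecke correspondences}

\begin{lemma}\label{hecke}
Let $\gamma'$, $\gamma''$ and $\gamma=\gamma'+\gamma''$ be primitive, with cores $\cL'$, $\cL''$ and $\cL$ for some generic parameters. Assume that for all $F'\in\cL'$ and $F''\in\cL''$ we have $\Hom(F',F'')=0$, and that every non-split extension
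\[
0\to F''\to F\to F'\to0
\]
belongs to $\cL$. Let $P$ be the space of these extensions up to scalars.
\begin{enumerate}
\item For $a\in\cH_{\gamma'}$, $b\in\cH_{\gamma''}$ and $l\ge0$, we have $a_{(l)}b\in\cH_\gamma$.
\item If moreover $\Hom(F'',F')$ always vanishes, then the functionals of the classes in $H_*(P)$ lie in the $\Q[D]$-span of these products.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\cL'\times\cL''$, represent $\RHom(F',F'')$ by a complex of bundles $A\to B$ in degrees $1$ and $2$. Then $P\subset\mathbb P(A)$ is the zero locus of $\mathcal O(-1)\to B$. It carries a universal extension of $F'\otimes\mathcal O(-1)$ by $F''$, and hence maps to $\cL$. For this extension $V=V'e^x+V''$, where $x=c_1(\mathcal O(-1))$.

Pull a class $u'\otimes u''$ back to $\mathbb P(A)$, and cap it with $x^l$ and with the localized Euler class of $B(1)$. This gives a class in $H_*(P)$. By the projective bundle formula and \eqref{rhom}, its value on $c$ is
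\[
\pm\,\mathrm{Res}_x\ x^l\Big\langle[u']\otimes[u''],\ c(V'e^x+V'')\prod_{\theta\in\Theta}(x-\theta)\Big\rangle .
\]
By \eqref{Y}, its functional is $\pm[u']_{(l)}[u'']$. The rules $(Da)_{(l)}=-la_{(l-1)}$ and $[D,a_{(l)}]=-la_{(l-1)}$ then give (1).

In case (2), $\Ext^2(F',F'')$ vanishes, so we may take $B=0$. The classes just constructed then span $H_*(P)$.
\end{proof}

\begin{lemma}\label{real}
Let $\beta=\alpha_i+m\delta$. Assume that $v\notin\Q\alpha_i$ and that $\Z\gamma+\Z\beta$ is saturated in $\hat L$. Then $e^\beta_{(l)}\cH_\gamma\subset\cH_{\gamma+\beta}$ for all $l\ge0$.
\end{lemma}

\begin{proof}
We may assume $v\ge0$. The core of class $\beta$ is the single sheaf $T=\mathcal O_{C_i}(m-1)$. Choose $\sigma$ general among the parameters for which $\gamma$ and $\beta$ have the same slope. Choose a nearby generic $\sigma_+$ for which $\beta$ has the larger slope.

Let $F$ be a $\sigma$-semistable sheaf of class $\gamma$ or $\gamma+\beta$, supported on $\bigcup C_i$. Its Jordan--H\"older factors have classes $r\gamma+r'\beta$, with integers $r\ge0$ and $r'$. Exactly one factor has $r=1$, and the others are copies of $T$. Hence $F$ is $\sigma_+$-stable if and only if $\Hom(T,F)=0$. This condition passes from $F''$ to any non-split extension of $T$ by $F''$. Now apply Lemma \ref{hecke}(1).
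\end{proof}

\begin{corollary}\label{lower}
\begin{enumerate}
\item If some coordinate $v_\infty$ equals $1$, then $\fc_\gamma\subset\cH_\gamma$.
\item For fixed coprime $n>0$ and $d$, the sum of the $\cH_\gamma$ is an $\mathfrak{sl}_N^k$-submodule of $\V$.
\item For fixed $d$ and a fixed regular type $\mu_1$ at the first puncture, the sum of the $\cH_\gamma$ is a submodule for the $k-1$ other copies of $\mathfrak{sl}_N$.
\end{enumerate}
\end{corollary}

\begin{proof}
In each case the saturation hypothesis of Lemma \ref{real} holds for the relevant $\beta$. Part (1) then follows from Lemma \ref{span}(3). In (2) and (3), the lemma gives stability under the zero modes of the $e^{\alpha_{[j,b]}}$. Conjugating by a transposition in $\mathfrak S_N^k$ gives stability under those of the $e^{-\alpha_{[j,b]}}$.
\end{proof}

\subsection{Crossing a wall}

Let $\gamma$ be primitive. Let $\sigma$ be any parameter, and let $\sigma_-$ and $\sigma_+$ be generic parameters close to it. The corresponding spaces $\cN_\pm$ are proper over $\cN^\sigma$, and isomorphic to it over the stable locus. Their cores $\cL_\pm$ share the open subset $\cL^s$ of $\sigma$-stable sheaves.

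We normalize all universal sheaves by trivializing one fixed product of powers of the $\det V_i$, $i\in I\cup\{\delta\}$, on which scalars act with weight one. They then agree on common open sets.

\begin{lemma}\label{flop}
Suppose that $u_\pm\in H_*(\cL_\pm)$ have the same restriction to the Borel--Moore homology of $\cL^s$. Then $[u_-]-[u_+]$ is the functional of a class in $H_*(\cL_+\setminus\cL^s)$.
\end{lemma}

\begin{proof}
Let $\Gamma\subset\cN_-\times_{\cN^\sigma}\cN_+$ be the closure of the diagonal of the stable locus. It is proper over the two smooth varieties $\cN_\pm$. So it induces adjoint maps
\[
\Gamma_*:H_*(\cL_-)\to H_*(\cL_+),\qquad \Gamma^*:H^*(\cN_+)\to H^*(\cN_-).
\]
Over a dense open subset of $\fa_v$, the correspondence $\Gamma$ is the identity. Restriction to a fibre is injective on cohomology, so $\Gamma^*c(V)=c(V)$ for all $c\in R$. Therefore $[\Gamma_*u_-]=[u_-]$.

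Over $\cL^s$ the correspondence is also the identity. So $\Gamma_*u_--u_+$ restricts to zero there, and it comes from the closed complement.
\end{proof}

\subsection{Moving the stability condition to infinity}

\begin{proposition}\label{ray}
Let $\gamma$ be regular of rank $n$. Suppose that for some $j\ge2$,
\[
\mu_j=(m_1,\dots,m_a,1^r,0,\dots,0)\qquad\text{with } 0<r<n .
\]
Then $\cH_\gamma$ is contained in the $\Q[D]$-span of the products $(\cH_{\gamma'})_{(l)}\cH_{\gamma''}$, $l\ge0$, over the decompositions $\gamma=\gamma'+\gamma''$ of the following two kinds.
\begin{enumerate}
\item[(i)] Both $\gamma'$ and $\gamma''$ are regular, of rank less than $n$.
\item[(ii)] One of them is a leg root. The type of the other is obtained from $\mu$ by moving one unit of $\mu_j$ from a position $>a$ to a position $\le a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\mathcal U$ for this span. Put $\eta(v'):=n\,v'_{[j,a]}-r\,v'_0$, so that $\eta(v)=0$. Choose a very general $\sigma$ and consider the ray $\sigma+s\eta$, $s\ge0$. The slope of $\gamma$ is constant along it.

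The ray meets the walls at a discrete set of values of $s$. At each of them, the classes having the slope of $\gamma$ span a lattice of rank two. Those which are not proportional to $\gamma$ satisfy $\eta\ne0$, since otherwise they would have the slope of $\gamma$ at $s=0$ as well.

\emph{Step 1. At a wall, a strictly semistable sheaf in the core has exactly two Jordan--H\"older factors, and their classes are of kind (i) or (ii).}

We use Proposition \ref{moduli}(2). A factor of rank zero is a leg root with $\eta\ne0$, so it involves the vertex $[j,a]$. In particular it has zero type at the first puncture. The types at the first puncture of the factors of positive rank are therefore non-negative vectors with sum $\mu_1$. Since $\gamma$ is regular they have disjoint supports, so they are linearly independent.

If no factor has rank zero, there are thus exactly two factors, and we are in case (i). Otherwise there is exactly one factor of positive rank, and all the others have the same class $\beta$. Subtracting $\beta$ removes one unit from a position $>a$, where $\mu_j$ is at most $1$. The factor of positive rank has non-negative type, so $\beta$ occurs only once. This is case (ii).

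\emph{Step 2. At a wall, the functionals of $H_*(\cL_\pm\setminus\cL^s)$ lie in $\mathcal U$.}

Let $\gamma',\gamma''$ be a pair of classes occurring in Step 1. Every semistable sheaf in the core of class $\gamma'$ is stable, because otherwise a direct sum would have three factors. The same holds for $\gamma''$. So these two cores do not change when the parameter is perturbed to a generic one.

There are no non-zero maps between their members, which are non-isomorphic stable sheaves of equal slope. Order the pair so that $\gamma''$ has the smaller $\sigma_+$-slope. A sheaf with these factors is then $\sigma_+$-stable if and only if it is a non-split extension of $F'$ by $F''$, and it determines this extension. Hence $\cL_+\setminus\cL^s$ is the bijective image of a finite disjoint union of projective bundles $P$ as in Lemma \ref{hecke}(2). These are compact, so the bijection is a homeomorphism, and that lemma applies. The argument for $\cL_-$ is the same.

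\emph{Step 3. Conclusion.}

The cohomology of $\cL^\sigma_\gamma$ is pure. So its homology is spanned by the images of the homology of resolutions of its irreducible components \cite[8.2.5]{De}. Fix a component $Y$, and let $F$ be its generic member.

The largest subsheaf of $F$ supported on $C_{[j,a]}$ has class $r\alpha_{[j,a]}+m\delta$ for some $m$. Its slope tends to $+\infty$ with $s$. So there is a first wall $s_0$ at which $F$ is not stable.

For each of the finitely many chambers before $s_0$, we have a rational map from $Y$ to the core of that chamber. Choose a resolution $\tilde Y\to Y$ on which all these maps are morphisms. A class $u\in H_*(\tilde Y)$ then has an image in each of these cores.

At a wall before $s_0$, the two maps from $\tilde Y$ to $\cL_\pm$ agree generically. So they induce the same map to the moduli space of semistable sheaves at that wall. The two images of $u$ therefore have the same restriction to $\cL^s$. By Lemma \ref{flop} and Step 2, their functionals are congruent modulo $\mathcal U$.

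In the last chamber, $\tilde Y$ maps into the closed set of sheaves which are not stable at $s_0$. By Step 2, the last functional lies in $\mathcal U$. Hence so does the first.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first treat regular classes, by induction on $n$. Corollary \ref{lower}(1) gives $\fc_\gamma\subset\cH_\gamma$. For $n=1$, either $\gamma$ is a line root and $\cH_\gamma\subset\Q[D]e^\gamma\subset\fc$, or $\cH_\gamma=0$.

Let $n\ge2$ and fix a regular type $\mu_1$. Consider
\[
M:=\bigoplus\cH_\gamma/\fc_\gamma ,
\]
where the sum is over all $d$ and all $\mu_2,\dots,\mu_k$. By Lemma \ref{span}(2) and Corollary \ref{lower}(3), $M$ is an $\mathfrak{sl}_N^{k-1}$-module. Its weights are non-negative. Suppose that $M\ne0$, and let $(\mu_2,\dots,\mu_k)$ be its largest weight in the lexicographic order. This is a highest weight, so each $\mu_j$ is a partition of $n$.

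If $\mu_j=(n)$ for all $j\ge2$, then \eqref{norm} gives $(v,v)=n^2+n>2$. There is then no stable sheaf, which is a contradiction. So some $\mu_j$ with $j\ge2$ has the form $(m_1,\dots,m_a,r)$ with $0<r<n$.

Since $N\ge n$, the Schur module of highest weight $\mu_j$ also has the weight $(m_1,\dots,m_a,1^r)$. Hence $\cH_{\tilde\gamma}\ne\fc_{\tilde\gamma}$ for some class $\tilde\gamma$ whose type is obtained from $\mu$ by this replacement. Apply Proposition \ref{ray} to $\tilde\gamma$.

The products of kind (i) lie in $\fc$ by induction. In a product of kind (ii), the factor attached to the leg root lies in $\fc$. The other factor has a weight which is lexicographically larger than $(\mu_2,\dots,\mu_k)$. That weight does not occur in $M$, so this factor lies in $\fc$ too. Thus $\cH_{\tilde\gamma}=\fc_{\tilde\gamma}$, a contradiction. The theorem holds for regular classes.

Now let $\gamma$ be any primitive class of rank $0<n\le N$. Translations preserve $\fc$, and they change $d$ by arbitrary multiples of $\gcd(v)$. So we may assume that $d$ is prime to $n$. With $n$ and $d$ fixed, both $\bigoplus\cH_\gamma$ and $\bigoplus\fc_\gamma$ are sums of Schur modules of degree $n$ for the first copy of $\mathfrak{sl}_N$. Such a module is generated by its weight space $(1^n)$. The two weight spaces $(1^n)$ coincide by the regular case, so the two modules coincide. \qed

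\medskip
Proposition \ref{betti} and Theorem \ref{main} give $H_*(\mathfrak M)\cong\fc_\gamma$. The operator $D$ is adjoint to differentiation with respect to the generator of $H^*(B\Gm)$. So $\fc_\gamma$ is free over $\Q[D]$, and $H_*(\cM)\cong\fg_\gamma$. Dually $H^*(\mathfrak M)=R/J$, and Theorem \ref{B} follows from Lemma \ref{ideal}.

\section{Monodromic Weyl group action}

\subsection{The family over the space of eigenvalues}

\begin{proof}[Proof of Theorem \ref{C}(1)]
Let $\pi$ be the smooth family of the varieties $\cM$ over the space of generic eigenvalues of type $\mu$. Over a small ball we may choose the logarithms $\lambda_{j,b}$ continuously. The tautological classes, normalized by $c_1(V_0)=0$, are then defined on the total space over this ball.

Cup product with these classes, followed by the trace, gives a morphism from $\bigoplus_iR^i\pi_!\Q$ to the constant sheaf with fibre $\fg_\gamma$. By Poincar\'e duality, its stalks are the isomorphisms $H_*(\cM)\cong\fg_\gamma$. So it is an isomorphism of sheaves, and the tautological classes are flat.

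Continuation along a loop replaces $\lambda$ by $\lambda-\eta$ for some $\eta\in\mu^\perp$. This adds $\sum\eta_{j,b}W_{j,b}$ to $V_\delta$ and does not change the eigenbundles. Relabelling the eigenvalues together with their logarithms permutes the eigenbundles and does not change $V_\delta$. The tautological classes generate the ring, so this determines the monodromy.
\end{proof}

In particular, a small loop around a wall of non-generic eigenvalues acts trivially. The action of the finite group $W_\mu$ depends on the choice of logarithms, and two choices give isomorphic representations.

\begin{example}
Take $n=2$ and $k$ regular classes. Every word has $h_{12}=k$. Put $u=x_1-x_2$ and impose $x_1+x_2=0$. Then $H^*(\cM)$ is the subring of
\[
\Q[u,y,\epsilon_1,\dots,\epsilon_k]/(u^{k-2},\ \epsilon_j^2-1)
\]
generated by $yu$ and the $\epsilon_ju$. The even Betti numbers are $1,5$ for $k=4$, and $1,6,17$ for $k=5$. The lattice $\mu^\perp$ adds linear combinations of the $\epsilon_j$ to $y$. For $k\ge4$ the monodromy group is therefore infinite.
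\end{example}

\subsection{The weight filtration}

\begin{proof}[End of the proof of Theorem \ref{A}]
The sheaves $R^i\pi_!\Q$ are locally constant, so they underlie variations of mixed Hodge structure \cite{Sa}. Their weight filtrations are flat and their Hodge numbers are locally constant. Eigenvalues of finite order are dense in the space of generic eigenvalues. So we may assume that all the $\lambda_{j,b}$ are rational.

Choose a finite Galois cover $\Sigma\to\mathbb P^1$ on which the local monodromies become trivial. It induces an algebraic map from $\mathfrak M$ to the stack of local systems on $\Sigma$. By Shende's theorem \cite{Sh}, the class $\int_\Sigma\ch_{l+1}$ of the universal flat bundle has Hodge type $(l+1,l+1)$.

The pull-back of $\bar E$ differs from this flat bundle by modifications along the eigenbundles. By Riemann--Roch, Shende's class is therefore a non-zero multiple of
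\[
\phi'_l:=l!\,\ch_l\Big(V_\delta-V_0+\sum\lambda_{j,b}W_{j,b}\Big).
\]
The eigenbundles are algebraic, so $p_{j,b,l}$ has type $(l,l)$. Thus the cohomology ring is generated by classes of Tate type.

The virtual bundle defining $\phi_l'$ has rank zero. So $\phi'_l$ is obtained from $\phi_l$ by the substitution attached to a rational $\eta$ with $\sum\eta_{j,b}\mu_{j,b}=0$. By Lemma \ref{ideal}, this substitution preserves $J$. It carries the part of $R/J$ of bidegree $(l,m)$ onto the classes of degree $2l$ and type $(l+m,l+m)$. Removing the factor $H^*(B\Gm)$ gives the formula for $\cM$.
\end{proof}

\subsection{The toroidal action}

\begin{proof}[Proof of Theorem \ref{C}(2)]
Let $\mathcal W:=\bigoplus_{v_\infty=1}\fc_\gamma$. By Lemma \ref{span}(3), it is stable under the non-negative modes of the $e^{\alpha_i+m\delta}$ with $i\ne\infty$. It is generated under these modes by the vectors $D^le^{\alpha_\infty+m\delta}$.

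Let $\mathfrak h$ be the $\Q[D]$-span of the vectors $e^{m\delta}$ and $h(-1)e^{m\delta}$, $h\in\hat L$. The non-negative products of an element of $\mathfrak h$ with $e^{\alpha_i+m\delta}$ lie in $\sum_{m'}\Q[D]e^{\alpha_i+m'\delta}$. So $\mathfrak h$ preserves $\mathcal W$. The non-negative products of $e^{-\alpha_i+m\delta}$ with $e^{\alpha_{i'}+m'\delta}$ vanish for $i\ne i'$, and lie in $\mathfrak h$ for $i=i'$. By the Jacobi identity, the non-negative modes of $e^{-\alpha_i+m\delta}$, $i\ne\infty$, preserve $\mathcal W$.

If $(\beta,\beta)=2$, a non-negative mode of $e^\beta$ does not raise the conformal weight. The conformal weights in $\V_{\gamma+r\beta}$ are at least $\frac12(\gamma+r\beta,\gamma+r\beta)$, which tends to infinity with $r$. So these modes are locally nilpotent.
\end{proof}

The operator $e^{\alpha_i+m\delta}_{(l)}$ is the conjugate of $e^{\alpha_i}_{(l)}$ by a translation. The two loop variables therefore have different origins. One comes from the Chern class of the Hecke line bundle, as for quiver varieties. The other comes from the monodromy of the eigenvalues, which has no additive counterpart.

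\section{Consequences for the algebra spanned by Kostka polynomials}\label{s6}

Let $N\ge n$. By Lemma \ref{ideal}, the dimension of $\fg_\gamma^{\,l,m}$ depends only on the type $\mu$ of $\gamma$. Define
\[
\mathbb G_n(z,w):=\sum_{\mu,l,m}\dim\fg_\gamma^{\,l,m}\;z^{2m}\,w^{2-(v,v)-2l}\prod_{j,b}X_{j,b}^{\mu_{j,b}},
\]
where $\mu$ runs over the types of rank $n$. This function is symmetric in each of the $k$ alphabets $X_j$. At $z=1$ it is the graded character of the rank $n$ part of $\fc/D\fc$, for fixed $d$, as a representation of $\mathfrak{sl}_N^k$.

The variety $\cM$ has dimension $2-(v,v)$. By Poincar\'e duality, Theorem \ref{A} says that its mixed Hodge polynomial with compact supports is
\[
H_c(\cM;q,u)=(u\sqrt q)^{\dim\cM}\,\big\langle h_\mu,\ \mathbb G_n(1/\sqrt q,\ u\sqrt q)\big\rangle ,
\]
where $h_\mu=\prod_jh_{\mu_j}[X_j]$. The conjecture of \cite{HLV} is the same formula with the genus zero kernel $\mathbb H_n$, which depends only on $z^2$ and $w^2$, in place of $\mathbb G_n$. Mellit \cite{Me1} proved it at $q=1$.

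\begin{corollary}
\begin{enumerate}
\item $\mathbb G_n(1,w)=\mathbb H_n(1,w)$. Thus modified Macdonald polynomials compute the graded root multiplicities of $\fc$ in every primitive class of positive rank.
\item The conjecture of Hausel, Letellier and Rodriguez-Villegas for punctured spheres is equivalent to the identity $\mathbb G_n(z,w)=\mathbb H_n(z,w)$.
\item For $k=4$, the structure coefficients of the algebra spanned by Kostka polynomials satisfy
\[
c^{1^n}_{\lambda,\nu}(1,t)=(-1)^{n-1}\big\langle s_\lambda[X_1]\,s_\nu[X_2]\,p_{(n)}[X_3]\,h_{(n-1,1)}[X_4],\ \mathbb G_n(1,\sqrt t)\big\rangle .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Generic eigenvalues exist for every type, so (1) and (2) follow from the preceding formula and Mellit's theorem. Part (3) follows from (1) and from the identity of Rodriguez-Villegas proved in \cite[Section 7]{Ba1}. That identity expresses $(-1)^{n-1}c^{1^n}_{\lambda,\nu}(q,t)$ as the same pairing with $\mathbb H_n(\sqrt q,\sqrt t)$.
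\end{proof}

\end{document}
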